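\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\pr}{\mathbf P}
\newcommand{\e}{\mathbf E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\LE}{LE}
\DeclareMathOperator{\esc}{esc}
\DeclareMathOperator{\cp}{cap}

\begin{document}
\title[Local limit theorem for loop-erased random walk]
{Local limit theorem for the length of loop-erased random walk in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M_n$ be the length of the loop-erasure of a simple random walk on $\Z^3$ stopped on leaving the ball of radius $n$, and let $\beta$ be its growth exponent. We prove a local limit theorem for $M_n$, with a limiting density which is smooth and positive on $(0,\infty)$. We also prove that loops of even length $k$ are erased with frequency of exact order $k^{-1-2/\beta}$, as predicted by D.~Dhar and A.~Dhar in 1997.
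\end{abstract}

\maketitle

\section{Introduction, main results and discussion}

Let $\{S_j\}$ be the simple random walk on $\Z^3$ with $S_0=0$. Its loop-erasures $\LE(S[0,j])$, $j\ge0$, are self-avoiding paths defined by the following recursion. If $S_{j+1}$ does not lie on $\LE(S[0,j])$, then it is appended to this path. Otherwise the new step closes a loop, and the path is cut back to the vertex $S_{j+1}$. By transience, these paths converge to an infinite path $\gamma$.

Write $|\eta|$ for the number of steps of a path $\eta$. Let $\tau_n$ be the exit time from $B_n=\{x\in\Z^3:|x|<n\}$ and set $\gamma_n=\LE(S[0,\tau_n])$. We shall study
$$
M_n:=|\gamma_n|\quad\text{and}\quad
\Lambda_j:=|\LE(S[0,j-1])|+1-|\LE(S[0,j])|.
$$
Thus $\Lambda_j$ is the length of the loop erased at time $j$.

The loop-erased random walk (LERW) was introduced by Lawler~\cite{Law80}. In dimension three, the existence of a scaling limit for its trace is due to Kozma~\cite{Koz}, and this limit has recently been characterized by Cai, Li and Shiraishi~\cite{CLS}. Shiraishi~\cite{Shi} proved that $\e M_n=n^{\beta+o(1)}$ for some $\beta$, and earlier estimates of Lawler~\cite{Law99} give
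$$
1<\beta\le 5/3.
$$
Cai~\cite{Cai} has improved the lower bound to $3/2$, and simulations~\cite{Wil10} suggest that $\beta\approx1.624$. We shall only use the inequalities $1<\beta<2$.

Li and Shiraishi~\cite{LS19} obtained estimates of the right order. Let $S'$ be an independent copy of $S$, with exit times $\tau_n'$, and let $\gamma^{(n)}$ be the path $\gamma$ stopped on leaving $B_n$. By Corollary~1.3 in \cite{LS19} and the comparison of escape probabilities in Section~6.2 of \cite{Shi},
\begin{equation}\label{eq:Es}
\pr\big(S'[1,\tau'_n]\cap\gamma^{(n)}=\emptyset\big)\asymp n^{\beta-2}.
\end{equation}
(We write $\asymp$ when the ratio of two quantities lies between two positive constants.)

Convergence in the natural parametrization was then proved in \cite{LS18}, and the explicit normalization was found by Hern\'andez-Torres, Li and Shiraishi~\cite[Theorem~1.7]{HLS}. They showed that
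\begin{equation}\label{eq:functional}
\big(n^{-1}\gamma_n(n^\beta t),\ 0\le t\le M_n/n^\beta\big)\quad\text{converges weakly}
\end{equation}
in the space of continuous curves, where the distance between curves $f_1,f_2$ of durations $t_1,t_2$ is $|t_1-t_2|+\max_{s\le1}|f_1(st_1)-f_2(st_2)|$. In particular,
\begin{equation}\label{eq:integral}
M_n/n^\beta\Rightarrow W,
\end{equation}
where $W$ is the duration of the limiting curve. By \cite{HLS}, $W$ is a constant multiple of the total Minkowski content measure of this curve.

Erased loops are related to the uniform spanning tree of $\Z^3$, constructed by Pemantle~\cite{Pem}. Let $e_1=(1,0,0)$ and let $\Lambda-1$ be the distance between $0$ and $e_1$ in this tree. So $\Lambda$ is the length of the cycle created by adding an edge. The planar version of $\Lambda$ was considered by Manna, Dhar and Majumdar~\cite{MDM}. D.~Dhar and A.~Dhar~\cite{DD} showed that, on a torus, the law of this cycle length is the size-biased law of the erased loop length. From a scaling argument they predicted that, for even $k$,
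\begin{equation}\label{eq:conj}
\pr(\Lambda=k)\ \text{ decays like }\ k^{-2/\beta}.
\end{equation}
Agrawal and Dhar~\cite{AD} used this prediction to estimate $\beta$ numerically.

The rigorous results known to us concern moments, tails or weak limits. This includes the tail exponents for the spanning tree found by Li, Liu and Shiraishi~\cite{LLS}. Such results do not control the probability of a single value, and \eqref{eq:integral} does not say whether $W$ has a density. The purpose of this paper is to prove the local version of \eqref{eq:integral} and to confirm \eqref{eq:conj}.

\begin{theorem}\label{thm:llt}
The random variable $W$ has a density $p\in C^\infty(\mathbb R)$, which is strictly positive on $(0,\infty)$, and
$$
\sup_{k\ge0}\left|n^\beta\,\pr(M_n=k)-p\big(k/n^\beta\big)\right|\to0
\quad\text{as }n\to\infty.
$$
\end{theorem}

\begin{theorem}\label{thm:cycle}
There exist constants $c,C>0$ such that, for all even $k\ge2$,
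$$
ck^{-2/\beta}\le\pr(\Lambda=k)\le Ck^{-2/\beta}.
$$
\end{theorem}

\begin{corollary}\label{cor:erased}
For even $k\ge2$,
$$
\lim_{j\to\infty}\pr(\Lambda_j=k)=\pr\big(\gamma(k-1)=e_1\big)
=\frac{\pr(\Lambda=k)}{k}\asymp k^{-1-2/\beta}.
$$
\end{corollary}

We do not prove that $k^{2/\beta}\pr(\Lambda=k)$ converges along even $k$.

Let us describe the method. Relation \eqref{eq:integral} determines $\e e^{i\theta M_n}$ for $\theta$ of order $n^{-\beta}$, and one has to show that all higher frequencies are negligible. Given $\theta$, we choose a scale $r$ with $|\theta|r^\beta\asymp1$. We then freeze the path outside many cubes of size $r$ and resample it inside them. This requires two ingredients:
\begin{itemize}
\item[(a)] with overwhelming probability, there are many cubes in which the path can be resampled independently;
\item[(b)] given the frozen part, the length inside such a cube has fluctuations of order $r^\beta$.
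\end{itemize}
The difficulty in (a) is that distant pieces of the path interact through random walk loops. We remove this interaction by conditioning on an auxiliary Poisson process of loops. The difficulty in (b) is that nothing is explicit in three dimensions. We use a recursion over scales, which shows that the length in a cube can take every order of magnitude above $r^\beta$. The same fact yields the lower bounds in both theorems.

Conditional independence was used to pass from integral to local limit theorems by Dobrushin and Tirozzi~\cite{DT} and by Penrose and Peres~\cite{PP}. Local changes of self-avoiding paths go back to Kesten~\cite{Kes}. Smoothing on many scales, for a non-Gaussian limit, appears in the work of Bollob\'as, Fill and Riordan~\cite{BFR} on Quicksort.

Section~2 collects estimates for random walks and their loop-erasures. Sections~3 and~4 deal with (b) and (a) respectively, and Section~5 with lower bounds. The theorems are proved in Sections~6 and~7. The letters $c,C$ stand for positive constants whose values may vary, while numbered constants stay fixed.

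\section{Estimates for random walks and their loop-erasures}

\subsection{Notation and known facts.}
For a path $\eta$ we denote its first and last vertices by $\eta^-$ and $\eta^+$, and we set $w(\eta)=6^{-|\eta|}$. Concatenation is written as a product, and a path is identified with its trace when convenient. Let $\|x\|$ be the maximum norm and $x^{(1)}$ the first coordinate of $x$. Distances refer to this norm. Set $Q(z,r)=\{x\in\Z^3:\|x-z\|\le r\}$, and let $\sigma_R$ be the first time at which a path has norm at least $R$. For a finite set $V$ put
$$
T_V=\min\{j\ge1:S_j\in V\},\quad \esc_V(x)=\pr_x(T_V=\infty),\quad
\cp V=\sum_{x\in V}\esc_V(x).
$$
Let $\esc_V(x,t)$ be the probability that the walk from $x$ reaches distance $t$ from $x$ before $T_V$.

We use the following facts from \cite{LL} without further comment. The Green function satisfies $G(x,y)\le C/(1+\|x-y\|)$, and $\cp Q(z,r)\le Cr$. A walk started outside $Q(z,5r/4)$ avoids $Q(z,r)$ forever with probability at least $c$. Positive harmonic functions satisfy the Harnack inequality.

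We shall also force the walk to follow arcs. Fix $\delta>0$ and dilate a simple smooth arc by a large factor $r$. By the invariance principle, the walk \emph{follows} this arc, that is, traces a path within Fr\'echet distance $\delta r$ of it, with probability at least $c$. The Green function of a ball of radius $\delta r$ is at least $c/r$ on the concentric ball of half the radius. Hence the paths which follow the arc between prescribed lattice points next to its ends have total weight at least $c/r$. These bounds are uniform over compact families of arcs.

Let $\m$ be the random walk loop measure on unrooted loops, see \cite[Chapter~9]{LL}. It satisfies $\m(\ell)\le w(\ell)$. Set
$$
F_V(A)=\exp\m\{\ell:\ell\subset A,\ \ell\cap V\ne\emptyset\},\qquad F_V=F_V(\Z^3),
$$
so that $F_{V\cup V'}(A)=F_V(A)F_{V'}(A\setminus V)$.

Let $x\notin A$ and $Y\subset A^c\setminus\{x\}$. Denote by $H_A(x,Y)$ the total weight of the paths from $x$ to $Y$ whose inner vertices lie in $A$. Those among them with loop-erasure $\eta$ have total weight $w(\eta)F_\eta(A)$, see \cite[Section~9.5]{LL}. The loop-erasure $\omega$ of a path chosen in proportion to its weight is called the \emph{LERW in $A$ from $x$ to $Y$}. If $A^c$ is finite we also allow $Y=\infty$, with $H_A(x,\infty)=\esc_{A^c}(x)$. If $\zeta$ is a self-avoiding path from $x$ with all other vertices in $A$, then
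\begin{equation}\label{eq:start}
\pr(\omega\text{ starts with }\zeta)
=w(\zeta)F_\zeta(A)\frac{H_{A\setminus\zeta}(\zeta^+,Y)}{H_A(x,Y)}.
\end{equation}
Given this event, the rest of $\omega$ is the LERW in $A\setminus\zeta$ from $\zeta^+$ to $Y$. This is the domain Markov property. Similarly,
\begin{equation}\label{eq:laws}
\pr(\gamma_n=\zeta)=w(\zeta)F_\zeta(B_n),\qquad
\pr(\gamma\text{ starts with }\zeta)=w(\zeta)F_\zeta\esc_\zeta(\zeta^+).
\end{equation}
Applying \eqref{eq:Es} with $n=R$ and $n=4R$, we get
\begin{equation}\label{eq:Es2}
cR^{\beta-2}\le\e\esc_{\gamma[0,\sigma_R]}(0)
\le\e\esc_{\gamma[0,\sigma_R]}(0,R)\le CR^{\beta-2}.
\end{equation}

\subsection{Estimates for the simple random walk.}

\begin{lemma}\label{lem:loops}
{\rm(i)} The loops which meet $Q(z,2r)$ and leave $Q(z,3r)$ have measure at most $C$.

{\rm(ii)} Consider $N$ cubes of radius $3r$ at mutual distances at least $t/2\ge10r$, and put $\kappa=C_0Nr/t$ with $C_0$ large. A walk started at distance at least $t/4$ from all cubes visits $q$ of them with probability at most $\kappa^q$. The loops which meet a given cube and at least $q\ge1$ others have measure at most $C\kappa^q$.
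\end{lemma}
\begin{proof}
The claim about the walk follows from the strong Markov property.

Let $U=Q(z,\rho)$ and $U'=Q(z,3\rho/2)$. Call a visit to $U$ an entrance if it is the first one after some visit to the complement of $U'$. For $v\notin U'$, time reversal gives $\pr_v(T_U<\infty,S_{T_U}=u)\le C\esc_U(u)/\rho$. The number of entrances has a geometric tail. So, from any starting point, the expected number of entrances at $u$ is at most $C\esc_U(u)/\rho$.

A loop which meets $U$ and leaves $U'$ can be rooted so that it ends with an entrance. Such loops therefore have measure at most $C\cp(U)/\rho\le C$, and this proves (i). For (ii) we take $\rho=3r$ and count only the entrances made after $q$ other cubes have been visited.
\end{proof}

Part (i) of the next lemma is a variant of \cite[Proposition~3.5]{Mas}, see also \cite[Section~6.1]{Shi}.

\begin{lemma}\label{lem:half}
There exists a power of two $L\ge2$ such that the following holds for every finite $V\subset\{x^{(1)}\le0\}$.

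{\rm(i)} Let $s$ be a power of two. With probability at least $\frac15\esc_V(0,Ls)$, the walk reaches $\{x^{(1)}=s\}$ before $T_V$, before $\sigma_{Ls}$ and before reaching $\{x^{(1)}=-s\}$.

{\rm(ii)} The function $h(x)=\pr_x(S_j\notin V\text{ for all }j\ge0)$ satisfies $\max_{Q(0,t)}h\le Ch(te_1)$ for all integers $t\ge1$.
\end{lemma}
\begin{proof}
Let $T(t)$ be the first time when $|S^{(1)}|=t$, and set $f(t)=\pr(T(t)<T_V)$. Reflect the path after the last zero of $S^{(1)}$. This shows that at least half of $f(t)$ comes from paths ending in $\{x^{(1)}=t\}$. By the gambler's ruin formula,
$$
f(t)\le 2(s/t)f(s)\quad\text{for }t\le s,\qquad\text{and}\qquad 1\le6sf(s).
$$
Split $[0,T(s)]$ into the stages $[T(t),T(2t)]$, $t=\frac12,1,2,\ldots,\frac s2$, where $T(\frac12):=0$. If $\sigma_{Ls}\le T(s)$ then, in some stage beginning before $\sigma_{Ls}$, the walk moves by at least $L\sqrt{ts}/3$ inside a slab of width $4t$. Consequently, for $L$ large,
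$$
\pr\big(\sigma_{Ls}\le T(s),\ \sigma_{Ls}<T_V\big)
\le Cf(s)\sum_t\frac st\,e^{-cL\sqrt{s/t}}\le\frac{f(s)}4.
$$
Thus $\esc_V(0,Ls)\le5f(s)/4$, while the event in (i) has probability at least $f(s)/4$.

The mirror coupling shows that $h(x)\le h(\bar x)$ if $x^{(1)}<0$ and $\bar x$ is the reflection of $x$ in $\{x^{(1)}=0\}$. A Harnack chain in $\{x^{(1)}>0\}$ then gives
$$
h(y)\le C(1+\|y\|/t)^Ch(te_1)\quad\text{whenever }|y^{(1)}|=t.
$$
For $x\in Q(0,t)$ we have $h(x)\le\e_xh(S_{T(t)})$, and $\|S_{T(t)}\|/t$ has an exponential tail. This proves (ii).
\end{proof}

From distance $t\le s$ outside $Q(0,s)$, the walk avoids this cube forever with probability at least $ct/s$. Hence Lemma~\ref{lem:half}(i) implies that
\begin{equation}\label{eq:tip}
\esc_V(x,t)\le C\frac st\esc_V(x)\quad\text{if }V\subset Q(0,s),\ \|x\|=s,\ 1\le t\le s.
\end{equation}

\subsection{Estimates for the loop-erased walk.}
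In this subsection $\omega$ is the LERW in $A$ from $x$ to $Y$, and $\Gamma(z)$ is the expected number of visits to $z\in A$ by the underlying path. No constant depends on $A$, $x$ or $Y$. For a self-avoiding path $\eta$ set
$$
g(\eta)=w(\eta)F_\eta\esc_\eta(\eta^-)\esc_\eta(\eta^+).
$$
By \eqref{eq:laws} and \eqref{eq:Es2},
\begin{equation}\label{eq:gsum}
\sum_\eta g(\eta)\le C(1+\rho)^{\beta-2},
\end{equation}
where the sum is over the paths from a given point stopped on reaching distance $\rho$ from it. Bounds of the following type were developed by Barlow and Masson~\cite{BM}.

\begin{lemma}\label{lem:one}
If $z\in A$ is at distance $d$ from $A^c$, then $\pr(z\in\omega)\le Cd^{\beta-2}\Gamma(z)$. If $Q(z,6r)\subset A$, then $\Gamma\le C/r$ on $Q(z,2r)$.
\end{lemma}
\begin{proof}
Let $h_x(u)$ and $h_Y(u)$ be the probabilities that the walk from $u$ leaves $A$ at $x$ and in $Y$, respectively. (For $Y=\infty$ the latter means that it never leaves $A$.) These functions are harmonic in $A$, and $\Gamma=h_xh_Y/H_A(x,Y)$.

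Suppose that $\eta\subset Q(z,\rho)$ and $Q(z,3\rho)\subset A$. Summing \eqref{eq:start} over all $\zeta$ which end with $\eta$, we obtain
\begin{align}\label{eq:sub}
\pr(\eta\text{ is a subpath of }\omega)
&\le w(\eta)F_\eta\frac{H_{A\setminus\eta}(x,\eta^-)H_{A\setminus\eta}(\eta^+,Y)}{H_A(x,Y)}\nonumber\\
&\le Cg(\eta)\Gamma(z).
\end{align}
In the last step we stopped the walks from $\eta^\pm$ at distance $2\rho$ from $z$ and used the Harnack inequality. The first claim is trivial for $d<4$. Otherwise it follows from \eqref{eq:sub} and \eqref{eq:gsum} with $\rho=\lfloor d/4\rfloor$.

If $Q(z,6r)\subset A$ then the values of $\Gamma$ on $Q(z,2r)$ are comparable. Their sum is at most $\max_v\sum_uG(v,u)h_Y(u)/h_Y(v)\le Cr^2$, where $u$ and $v$ range over $Q(z,2r)$. This gives the second claim.
\end{proof}

From now on $r\ge4$ is a power of two. A \emph{crossing} at $(z,r)$ is a self-avoiding path in $Q(z,2r)$ which joins the planes of two opposite faces of $Q(z,r)$ and has its inner vertices strictly between these planes.

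\begin{lemma}\label{lem:short}
If $Q(z,6r)\subset A$, then the probability that $\omega$ contains a crossing at $(z,r)$ of length less than $r^\beta/K$ tends to zero as $K\to\infty$, uniformly in all other parameters.
\end{lemma}
\begin{proof}
We may assume that $r\ge L$. By \eqref{eq:sub} and Lemma~\ref{lem:one}, the probability is at most $Cr^{-1}\sum g(\eta)$, where the sum is over the short crossings. By symmetry, we may take $z=8re_1$ and consider only crossings from $\{x^{(1)}=7r\}$ to $\{x^{(1)}=9r\}$.

Put $n=16r$, $A_1=B_n\cap\{x^{(1)}<8r\}\setminus\{0\}$ and $A_2=B_n\cap\{x^{(1)}>8r\}$. Lemma~\ref{lem:half}(i) with $s=r/L$ gives
$$
H_{A_1\setminus\eta}(0,\eta^-)\ge\frac cr\esc_\eta(\eta^-),\qquad
H_{A_2\setminus\eta}(\eta^+,B_n^c)\ge c\esc_\eta(\eta^+).
$$
Let $\zeta_1,\zeta_2$ be loop-erasures of paths counted in these two quantities. By Lemma~\ref{lem:loops}(i),
$$
F_{\zeta_1\eta\zeta_2}(B_n)\ge cF_\eta F_{\zeta_1}(A_1\setminus\eta)F_{\zeta_2}(A_2\setminus\eta).
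$$
So $\gamma_n$ has the form $\zeta_1\eta\zeta_2$ with probability at least $cg(\eta)/r$. These events are disjoint for different $\eta$, because $\eta$ ends at the first visit to $\{x^{(1)}=9r\}$. Therefore
$$
\frac1r\sum g(\eta)\le
C\,\pr\big(\gamma_n\text{ covers distance $n/8$ in at most $n^\beta/K$ steps}\big).
$$
By \eqref{eq:functional}, the right-hand side tends to zero uniformly in $n$.
\end{proof}

\section{Resampling of the path inside a cube}

A \emph{frame} at $(z,r)$ is a triple $(V,a,b)$ with the following properties. The set $V$ is contained in $Q(z,3r)$, and $V\cap Q(z,r)=\{a,b\}$. The points $a,b$ lie on opposite faces of $Q(z,r)$, within distance $r/2$ of the centres of these faces. We call $r$ the size of the frame.

A \emph{filling} is a self-avoiding path $\omega\subset Q(z,2r)$ from $a$ to $b$ with no inner vertex in $V$. The \emph{law of the frame} is the probability measure on fillings
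$$
\nu(\omega)\propto w(\omega)F_\omega\big(Q(z,3r)\setminus V\big).
$$
Let $\eta$ be a self-avoiding path with ends outside $Q(z,3r)$. We say that $\eta$ \emph{has} this frame if $\eta=\eta'\omega\eta''$, where $\omega$ is a filling and $(\eta'\cup\eta'')\cap Q(z,3r)=V$. Then $a$ and $b$ are the first and the last points of $\eta$ in $Q(z,r)$. So $\eta$ determines both the frame and the filling.

Suppose that $\eta$ has frames $(V_i,a_i,b_i)$ with laws $\nu_i$ and fillings $\omega_i$ at $(z_i,r)$, $i\le J$, and that the cubes $Q(z_i,3r)$ are disjoint subsets of $A$. Let $\eta^\circ$ be $\eta$ without the inner vertices of the fillings. Any other choice of fillings gives a self-avoiding path with the same frames. By Lemma~\ref{lem:loops}(i),
\begin{equation}\label{eq:product}
1\le\frac{F_\eta(A)}{F_{\eta^\circ}(A)\prod_iF_{\omega_i}(Q(z_i,3r)\setminus V_i)}\le C^J.
\end{equation}
Hence, under the weights $w(\eta)F_\eta(A)$, the conditional law of the fillings given $\eta^\circ$ is within a factor $C^J$ of $\nu_1\otimes\cdots\otimes\nu_J$.

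A frame is called \emph{$K$-regular} if
$$
\sum_\omega|\omega|\nu(\omega)\le Kr^\beta\quad\text{and}\quad
\nu\big(|\omega|<r^\beta/K\big)\le1/4.
$$

\begin{lemma}\label{lem:regular}
There exists a function $\varepsilon(K)$, tending to zero as $K\to\infty$, with the following property. If $Q(z,6r)\subset A$, then any LERW in $A$ has at $(z,r)$ a frame which is not $K$-regular with probability at most $\varepsilon(K)$.
\end{lemma}
\begin{proof}
The case $Y=\infty$ follows from the others by exhausting $\Z^3$ with large cubes. Let $E$ be the event that there is a frame at $(z,r)$, and let $\nu$ be its law. By \eqref{eq:product}, the conditional law of the filling is at least $c\nu$. Lemma~\ref{lem:one} then gives $\e[\sum_\omega|\omega|\nu(\omega);E]\le Cr^\beta$. Every filling contains a crossing, so $\e[\nu(|\omega|<r^\beta/K);E]\to0$ uniformly by Lemma~\ref{lem:short}. It remains to apply the Markov inequality.
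\end{proof}

Frames will be produced by the following observation. Suppose that all visits of a path $\pi$ to $Q(z,3r)$ occur during a subpath which follows, within distance $r/10$, an axis-parallel segment of length $8r$ centred at $z$. Suppose also that the parts of $\pi$ before its first visit and after its last visit to $Q(z,r)$ are disjoint. Since $\LE(\pi)$ consists of steps of $\pi$ in their original order, it has to pass through $Q(z,r)$ along the segment. Hence it has a frame at $(z,r)$.

Fix a power of two $\lambda$ and an integer $m$ such that $Q(z,r/2)$ contains, for all large $r$, disjoint cubes $Q(z_i,6r/\lambda)$, $i\le m$, and
\begin{equation}\label{eq:gain}
\vartheta:=m\lambda^{-\beta}\ge2.
\end{equation}
This is possible because one can take $m\asymp\lambda^3$.

\begin{lemma}\label{lem:pattern}
There exists $c_1>0$ such that the following holds for every frame $(V,a,b)$ at $(z,r)$ with $r$ large. With probability at least $3c_1$, the LERW in $Q(z,3r)\setminus V$ from $a$ to $b$ is a filling which has frames at $(z_i,r/\lambda)$ for all $i\le m$.
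\end{lemma}
\begin{proof}
Put $E=\esc_V(a,r/4)\esc_V(b,r/4)$. Splitting off the two ends of a path, we see that $H_{Q(z,3r)\setminus V}(a,b)\le CE/r$.

The set $V\cap Q(a,r/4)$ lies on one side of the plane of the face containing $a$. By Lemma~\ref{lem:half}(i), with probability at least $\esc_V(a,r/4)/5$ the walk from $a$ reaches depth $r/(4L)$ in $Q(z,r)$ while staying in $Q(a,r/4)$ and avoiding $V$. The same holds for the reversed walk from $b$.

Join the two points so reached by a simple arc in the interior of $Q(z,r)$. Choose the arc to cross each cube $Q(z_i,5r/\lambda)$ once, along an axis. Let it stay away from $Q(a,r/4)$ after it enters the first of these cubes, and away from $Q(b,r/4)$ until it leaves the last one. The paths which follow this arc, with a small fixed $\delta$, have weight at least $c/r$. The concatenations of the three pieces thus have weight at least $cE/r$. By the observation above, their loop-erasures have the required frames.
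\end{proof}

\begin{lemma}\label{lem:step}
Set $L_1=L+10$. There exist $c_2>0$ and $L_2$ such that the following holds for large $r$ and every finite $V\subset\{x^{(1)}\le0\}$ containing $0$. With probability at least $2c_2$, the LERW in $V^c$ from $0$ to $\infty$ has a frame at $(L_1re_1,r)$ and stays in $Q(0,L_2r)$ until its last visit to $Q(L_1re_1,3r)$.
\end{lemma}
\begin{proof}
Let $L_2$ be a large even number, put $y=L_2re_1/2$, and let $h$ be as in Lemma~\ref{lem:half}(ii). By that lemma,
$$
\esc_V(0)\le\esc_V(0,Lr)\max_{Q(0,Lr)}h\le C\esc_V(0,Lr)h(y).
$$
We let the unconditioned walk go through three stages. First, it reaches $\{x^{(1)}=r\}$ as in Lemma~\ref{lem:half}(i). Second, it follows an arc in $\{x^{(1)}>0\}$ which goes to $(L+1)re_1$ inside $Q(0,(L+1)r)$ and then runs straight to $y$. This stage ends at a point $y'\in Q(y,r)$. Third, it avoids $V\cup Q(0,2L_1r)$ forever. For $L_2$ large, the last stage has probability at least
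$$
h(y')-\frac{CL_1}{L_2}\max_{Q(0,2L_1r)}h\ge ch(y).
$$
Together the stages have probability at least $c\esc_V(0,Lr)h(y)\ge c\esc_V(0)$. The loop-erasure of such a path has the required properties.
\end{proof}

Fix $K_1\ge1$ with $m\varepsilon(K_1)\le c_1$ and $\varepsilon(K_1)\le c_2$. From now on \emph{regular} means $K_1$-regular. It is important in the next statement that $A_0$ does not depend on $K$.

\begin{proposition}\label{prop:windows}
There exists $A_0\ge2$ with the following property. For every $K\ge1$ there are $c_K>0$ and $r_K$ such that the law of every regular frame of size $r\ge r_K$ satisfies
$$
\nu\big(xr^\beta\le|\omega|\le A_0xr^\beta\big)\ge c_K\quad\text{for all }x\in[1,K].
$$
\end{proposition}
\begin{proof}
Set $x_0=1/K_1$, $y_0=4K_1$ and
$$
x_{j+1}=\vartheta x_j,\qquad y_{j+1}=\vartheta y_j+K_1/c_1.
$$
We show by induction on $j$ that $\nu(x_jr^\beta\le|\omega|\le y_jr^\beta)$ is bounded away from zero over all regular frames of sufficiently large size. For $j=0$ this probability is at least $1/2$.

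The measure $\nu$ is the law of the LERW from Lemma~\ref{lem:pattern}, conditioned to be a filling. By Lemmas~\ref{lem:regular} and~\ref{lem:pattern}, with $\nu$-probability at least $2c_1$ the filling has regular frames at all $(z_i,r/\lambda)$. Moreover, $\nu(|\omega|>K_1r^\beta/c_1)\le c_1$. So, with probability at least $c_1$, there are $m$ small regular frames and at most $K_1r^\beta/c_1$ steps outside their fillings.

Condition on the path outside the small fillings. By \eqref{eq:product} and the induction hypothesis, with probability bounded away from zero they all have lengths between $x_j(r/\lambda)^\beta$ and $y_j(r/\lambda)^\beta$. In view of \eqref{eq:gain}, this proves the claim for $j+1$.

Since $\vartheta\ge2$, we have $y_j\le\vartheta^j(y_0+K_1/c_1)$. Thus $y_j/x_j$ is bounded. Given $x\ge1$, take the least $j$ with $x_j\ge x$. Then $x_j\le\vartheta x$, and so $y_j\le A_0x$ for a constant $A_0$.
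\end{proof}

Fix a power of two $r_0\ge r_{2A_0}$ such that Lemma~\ref{lem:step} holds for $r\ge r_0$.

\begin{corollary}\label{cor:osc}
For $0<|\theta|\le\pi/2$ there exists a size $r\ge r_0$ such that $r^\beta\le C/|\theta|$ and, for every regular frame of size $r$,
$$
\sum_{\omega,\omega'}\nu(\omega)\nu(\omega')\big(1-\cos(\theta|\omega|-\theta|\omega'|)\big)\ge c.
$$
\end{corollary}
\begin{proof}
Suppose first that $2A_0^2|\theta|r_0^\beta\le1$, and take the largest size $r$ with $2A_0^2|\theta|r^\beta\le1$. Apply Proposition~\ref{prop:windows} with $x=2A_0$ and with $x=1$. It shows that $|\theta|(|\omega|-|\omega'|)\in[1/(8A_0),1]$ with probability at least $c$.

For the remaining $\theta$ take $r=r_0$. Up to translation there are finitely many frames of this size, and each has two fillings whose lengths differ by $2$.
\end{proof}

\section{Estimates for the characteristic function of the length}

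We treat two measures of the form $\mu(\eta)=w(\eta)F_\eta(D)$ at the same time. In both cases $R$ is a positive integer.
\begin{itemize}
\item[(I)] $D=B_n$ and $\mu$ is the law of $\gamma_n$. We assume that $R\le n/4$ and set $Z_R=1$.
\item[(II)] $D=\Z^3$ and $\mu$ lives on the self-avoiding paths from $0$ to $e_1$. Its total mass is $G(0,e_1)$. We set $Z_R=R^{\beta-3}$.
\end{itemize}

For a size $r\ge r_0$ put
$$
N=\big\lfloor\tfrac12(R/r)^{1/4}\big\rfloor,\qquad t=N^3r,\qquad s_j=\lceil R/2\rceil+jt,\quad 0\le j\le N.
$$
Let $\eta$ be a path with $\sigma_{s_N}<\infty$. For $j<N$ let $v_j$ be the outer normal to a face of $Q(0,s_j)$ containing $\eta(\sigma_{s_j})$, chosen by a fixed rule. Set
$$
z_j=\eta(\sigma_{s_j})+L_1rv_j,\qquad U_j=Q(z_j,3r).
$$
If $N\ge N_0$, a large constant, then $t>L_2r$, $s_N\le3R/4$ and
$$
U_j\subset\{s_j<\|x\|<s_j+t/2\}.
$$
Lemma~\ref{lem:loops}(ii) then applies to these cubes with $\kappa=C_0N^{-2}$.

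We call $j$ \emph{good} for $\eta$ if $\eta$ has a regular frame at $(z_j,r)$ and does not visit $U_j$ after $\sigma_{s_{j+1}}$. Changing the fillings at good indices affects neither the points $z_j$, nor the set of good indices, nor the path after $\sigma_R$.

\begin{lemma}\label{lem:many}
We have $\mu(\sigma_R<\infty)\le CZ_R$. Moreover, there exists $c_3>0$ such that, for $N\ge N_0$,
$$
\mu\big(\sigma_R<\infty,\text{ fewer than $c_3N$ indices are good}\big)\le CZ_Re^{-cN}.
$$
\end{lemma}
\begin{proof}
We may assume that $R$ is large. Fix $\alpha=\eta[0,\sigma_R]$. The measure $\mu$ on the paths starting with $\alpha$ is the image of the weights $w(\alpha)F_\alpha(D)w(\pi)$ under the map $\pi\mapsto\alpha\LE(\pi)$. Here $\pi$ starts at $\alpha^+$ and does not return to $\alpha$. It ends on leaving $B_n$ in case (I), and at any visit to $e_1$ in case (II).

Split off the part of $\pi$ until it reaches distance $R/8$ from $\alpha^+$. By \eqref{eq:tip}, these parts have total weight at most $C\esc_\alpha(\alpha^+)$. In case (II), split off also the part after the last visit to $\{\|x\|\ge R/8\}$. By time reversal, these parts have total weight at most $6\esc_{\alpha[0,\sigma_{R/8}]}(0,R/8)$. The remaining part of $\pi$ is estimated by Lemma~\ref{lem:loops}(ii), and in case (II) it carries an additional Green function factor $C/R$. Using \eqref{eq:laws} we obtain, for $q\ge0$,
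\begin{align}\label{eq:cont}
&\mu\big(\eta\text{ starts with $\alpha$ and then visits at least $q$ cubes }U_j\big)\nonumber\\
&\hspace{3cm}\le C\kappa^q\,b(\alpha)\,\pr(\gamma[0,\sigma_R]=\alpha).
\end{align}
Here $b=1$ in case (I), and $b(\alpha)=R^{-1}\esc_{\alpha[0,\sigma_{R/8}]}(0,R/8)$ in case (II). By \eqref{eq:Es2}, $\e b(\gamma[0,\sigma_R])\le CZ_R$. The case $q=0$, in which the cubes play no role, gives the first claim.

Put $s_{N+1}=R$ and let $\mathcal F_j$ be generated by $\gamma[0,\sigma_{s_j}]$. Let $I_j$ be the indicator that $j$ is good for $\gamma[0,\sigma_{s_{j+1}}]$. The domain Markov property and Lemmas~\ref{lem:regular} and~\ref{lem:step} give $\e[I_j|\mathcal F_j]\ge c_2$. Hence
\begin{equation}\label{eq:I}
\pr\Big(\sum_{j<N}I_j<c_2N/2\,\Big|\,\mathcal F_0\Big)\le e^{-cN}.
\end{equation}
For $1\le j\le N$ let $Y_j$ be the number of cubes $U_i$, $i<j$, which $\gamma$ visits between $\sigma_{s_j}$ and $\sigma_{s_{j+1}}$. By \eqref{eq:tip}, applied with the distance $t/4$, and by Lemma~\ref{lem:loops}(ii),
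$$
\pr(Y_j\ge q|\mathcal F_j)\le C(R/t)\kappa^q\le CN\kappa^q.
$$
So $\e[e^{Y_j}|\mathcal F_j]\le1+C/N$. Since $Y_j$ is $\mathcal F_{j+1}$-measurable,
\begin{equation}\label{eq:Y}
\pr\Big(\sum_{j=1}^NY_j\ge c_2N/8\,\Big|\,\mathcal F_0\Big)\le Ce^{-c_2N/8}.
\end{equation}
An index with $I_j=1$ is good unless $U_j$ is visited after $\sigma_{s_{j+1}}$. The factor $b$ is $\mathcal F_0$-measurable. So \eqref{eq:I}, \eqref{eq:Y} and \eqref{eq:cont}, with $q=0$ and with $q=\lceil c_2N/8\rceil$, prove the lemma with $c_3=c_2/4$.
\end{proof}

Write a path with $\sigma_R<\infty$ as $\eta=\alpha\xi$, where $\alpha=\eta[0,\sigma_R]$, and define
$$
f_{R,\xi}(j)=\sum_{\alpha:\,|\alpha|=j}\mu(\alpha\xi).
$$

\begin{proposition}\label{prop:char}
For $|\theta|\le\pi/2$,
$$
\sum_\xi\Big|\sum_je^{i\theta j}f_{R,\xi}(j)\Big|
\le CZ_R\exp\Big\{-c\big(|\theta|R^\beta\big)^{1/(4\beta)}\Big\}.
$$
\end{proposition}
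\begin{proof}
By the first claim of Lemma~\ref{lem:many}, we may assume that $|\theta|R^\beta$ is large. Take $r$ from Corollary~\ref{cor:osc}. Then $N\ge c(|\theta|R^\beta)^{1/(4\beta)}\ge N_0$.

The left-hand side equals $\sum_\eta\mu(\eta)u_\xi e^{i\theta|\eta|}$ for suitable numbers $u_\xi$ of modulus one. Group into classes the paths which differ only in their fillings at good indices. The part $\xi$ is constant on each class. By Lemma~\ref{lem:many}, it suffices to show that
\begin{equation}\label{eq:class}
\big|\e e^{i\theta|\eta|}\big|\le Ce^{-cN}
\end{equation}
when $\eta$ is drawn, in proportion to $\mu$, from a class with at least $c_3N$ good indices.

Let $\omega_j$ be the fillings at the good indices, $\nu_j$ the laws of their frames, and $\eta^\circ$ the fixed part of the path. Call a loop in $D\setminus\eta^\circ$ \emph{linking} if it meets at least two good cubes $U_j$. Let $\Phi$ be the measure of the linking loops which meet $\bigcup_j\omega_j$. Every other loop in $D\setminus\eta^\circ$ meets at most one filling. Therefore the law of the fillings is proportional to
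$$
e^{\Phi}\prod_j\widetilde\nu_j(\omega_j)
$$
with certain probability measures $\widetilde\nu_j$. By Lemma~\ref{lem:loops}(i), $\widetilde\nu_j\ge c\nu_j$. Corollary~\ref{cor:osc} then gives
$$
\Big|\sum_\omega\widetilde\nu_j(\omega)e^{i\theta|\omega|}\Big|\le e^{-c_4}
\quad\text{for some }c_4\in(0,1).
$$

Given the fillings, let $\mathcal L$ be a Poisson process with intensity $\m$ on the linking loops which meet $\bigcup_j\omega_j$. Its normalizing factor $e^{-\Phi}$ cancels $e^\Phi$. If $k_\ell$ is the multiplicity of $\ell$ in $\mathcal L$, then the joint law is proportional to
$$
\prod_j\widetilde\nu_j(\omega_j)\prod_\ell\frac{\m(\ell)^{k_\ell}}{k_\ell!}\,
\mathbf 1\Big\{\text{every loop of $\mathcal L$ meets }\bigcup_j\omega_j\Big\}.
$$
Condition on $\mathcal L$ and on the fillings in the good cubes met by $\mathcal L$, and let $X$ be the number of these cubes. The indicator does not depend on the remaining fillings. So they are independent, with laws $\widetilde\nu_j$, and
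$$
\big|\e e^{i\theta|\eta|}\big|\le e^{-c_3c_4N}\,\e e^X.
$$
By the exponential formula for Poisson processes and Lemma~\ref{lem:loops}(ii),
$$
\e e^X\le\exp\Big\{CN\sum_{q\ge1}e^{q+1}\kappa^q\Big\}\le C.
$$
This proves \eqref{eq:class}.
\end{proof}

The parity of $|\alpha|$ is determined by the first vertex of $\xi$. So $f_{R,\xi}$ lives on one parity class, and it is recovered by Fourier inversion over $[-\pi/2,\pi/2]$. Thus Proposition~\ref{prop:char} implies that
\begin{equation}\label{eq:lip}
\sum_\xi\max_j\big|f_{R,\xi}(j+2)-f_{R,\xi}(j)\big|\le CZ_RR^{-2\beta}.
\end{equation}

\section{Lower bounds for local probabilities}

We first show that paths can be lengthened to any prescribed value. A few fillings bring the length close to the target, and the initial part of the path makes the exact adjustment.

\begin{proposition}\label{prop:lower}
For all $y,\varepsilon>0$ there exists $c>0$ such that the following holds, in cases {\rm(I)} and {\rm(II)}, for large $R$ and every integer $k\le yR^\beta$. Let $\mathcal E$ be a set of paths with $\mu(\mathcal E)\ge\varepsilon Z_R$ such that
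$$
\sigma_R<\infty,\qquad|\eta|\le k,\qquad|\eta|\equiv k\pmod2
\qquad\text{for all }\eta\in\mathcal E.
$$
Let $\mathcal E'$ consist of the paths which contain all vertices of some path in $\mathcal E$, apart from a set of capacity at most $\varepsilon R$. Then
$$
\mu\big(\eta\in\mathcal E',\ |\eta|=k\big)\ge cZ_RR^{-\beta}.
$$
\end{proposition}
\begin{proof}
In this proof the constants depend on $y$ and $\varepsilon$. Choose $s=\lfloor\varepsilon_1R\rfloor$ with $\varepsilon_1<1/4$ so small that $\cp Q(0,s)\le\varepsilon R/2$. We split paths at $\sigma_s$, writing $\eta=\alpha\xi$. Put $f_\xi=f_{s,\xi}$ and $f_\xi^*=\sum_jf_\xi(j)$. Call $\eta$ \emph{smooth} if
$$
f_\xi(|\alpha|)\ge\delta_1R^{-\beta}f^*_\xi\quad\text{and}\quad
\max_j|f_\xi(j+2)-f_\xi(j)|\le\delta_1^{-1}R^{-2\beta}f^*_\xi.
$$
The paths in $\mathcal E$ which violate the first condition have measure at most $\delta_1y\sum_\xi f_\xi^*\le C\delta_1Z_R$. By \eqref{eq:lip}, those which violate the second one also have measure at most $C\delta_1Z_R$. Fix $\delta_1$ so that the sum of these bounds is below $\varepsilon Z_R/3$, and put $\delta=\delta_1^2$. For a smooth path,
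\begin{equation}\label{eq:smooth}
f_\xi(j)\ge\tfrac12\delta_1R^{-\beta}f^*_\xi
\quad\text{if }\big|j-|\alpha|\big|\le\delta R^\beta\text{ and }j\equiv|\alpha|\pmod 2.
\end{equation}

Set $J=\lceil A_0y/\delta\rceil$ and take a size $r\in[\varepsilon_2R,2\varepsilon_2R]$. We choose $\varepsilon_2$ so small that three conditions hold. First, $JA_0r^\beta\le\delta R^\beta$. Second, $J\cp Q(0,3r)\le\varepsilon R/2$. Third, by Lemma~\ref{lem:many}, the paths in $\mathcal E$ with fewer than $J$ good indices have measure at most $\varepsilon Z_R/3$.

Among the paths with at least $J$ good indices, group into classes those which differ only in $\alpha$ and in the fillings at the first $J$ good indices. The classes which contain a smooth path from $\mathcal E$ have total measure at least $\varepsilon Z_R/3$, and they are contained in $\mathcal E'$. Fix such a class and a smooth path $\eta=\alpha\xi\in\mathcal E$ in it, with fillings $\omega_1,\ldots,\omega_J$. It suffices to show that a random member of the class has length $k$ with probability at least $cR^{-\beta}$.

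The cubes $U_j$ do not meet $Q(0,s)$, so the class is a product set. By \eqref{eq:product}, its normalized measure is at least $c$ times a product measure. Under this product measure the fillings $\omega_i'$ have the laws $\nu_i$ of their frames, and the length of the initial part has the law $f_\xi/f_\xi^*$. All members of the class have the parity of $k$. In view of \eqref{eq:smooth}, it remains to prove that
\begin{equation}\label{eq:coarse}
\pr\Big(\Big|\sum_i|\omega'_i|-T\Big|\le\delta R^\beta\Big)\ge c,
\quad\text{where }T=k-|\eta|+\sum_i|\omega_i|\in[0,yR^\beta].
\end{equation}

Draw two independent fillings $\omega_i^0,\omega_i^1$ from each $\nu_i$. The ratio $R/r$ is bounded. So, by Proposition~\ref{prop:windows}, with probability at least $c$ we have
$$
|\omega_i^0|\le A_0r^\beta\quad\text{and}\quad
\delta R^\beta/A_0\le|\omega_i^1|\le\delta R^\beta\quad\text{for all }i.
$$
On this event the sums $\Sigma_j=\sum_{i\le j}|\omega_i^1|+\sum_{i>j}|\omega_i^0|$ satisfy
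$$
\Sigma_0\le\delta R^\beta,\qquad \Sigma_J\ge yR^\beta,\qquad \Sigma_{j+1}-\Sigma_j\le\delta R^\beta.
$$
Hence one of them is within $\delta R^\beta$ of $T$. Each of these $J+1$ sums has the law of $\sum_i|\omega_i'|$, and \eqref{eq:coarse} follows.
\end{proof}

We next show that arbitrarily short paths are possible.

\begin{lemma}\label{lem:small}
For every $x>0$ we have $\liminf_{n\to\infty}\pr(M_n\le xn^\beta)>0$.
\end{lemma}
\begin{proof}
Let $\rho=\lfloor\varepsilon n\rfloor$ and $Q_j=Q(j\rho e_1,2\rho)$, and let $T_j$ be the hitting time of the plane $\{x^{(1)}=j\rho\}$, with $T_0=0$. Call the stage $S[T_j,T_{j+1}]$ successful if it stays in $Q_j$ and ends in $Q((j+1)\rho e_1,\rho)$. Given that the earlier stages were successful, this has probability at least $c$.

Let $\pr^*$ be the law under which every stage, given the past, is conditioned to be successful. For events determined by $S[0,\tau_n]$ we have $\pr\ge c^{\lceil n/\rho\rceil}\pr^*$. Since $\beta>1$, it suffices to show that $\e^*M_n\le C\varepsilon^{\beta-1}n^\beta$.

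Fix $z\in Q_j\cap B_n$, $z\ne0$. Put $i=\max\{j-6,0\}$, and let $T$ be the exit time from $D'=B_n\cap\{x^{(1)}<(j+6)\rho\}$. Under $\pr^*$ the point $z$ is visited only between $T_i$ and $T_{j+6}$. So $z\in\gamma_n$ implies that $T_i<T$ and $z\in\LE(S[0,T])$. Given $S[0,T_i]$, this event involves at most twelve stages. We may therefore drop their conditioning at the cost of a constant factor.

Let $\zeta$ be the initial part of $\LE(S[0,T_i])$, up to its first vertex which lies on $S[T_i,T]$. Given $\zeta$ and the walk until its last visit to $\zeta^+$ before $T$, the rest of $\LE(S[0,T])$ is a LERW in $D'\setminus\zeta$. Applying Lemma~\ref{lem:one} and averaging, we obtain
$$
\pr^*(z\in\gamma_n)\le\frac{Cd_z^{\beta-2}}{\min\{\rho,\|z\|\}},\qquad
d_z=\min\{\rho,\|z\|,\operatorname{dist}(z,B_n^c)\}.
$$
As $\beta>1$, the sum over $z\in Q_j\cap B_n$ is at most $C\rho^\beta$. At most $Cn/\rho$ of the cubes $Q_j$ meet $B_n$, and the required bound follows.
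\end{proof}

\section{Proof of the local limit theorem}

Proposition~\ref{prop:char} gives no decay near the frequency $\pi$. So we begin with the parity of $M_n$. Set
$$
\varphi_n(t)=\e e^{itM_n/n^\beta},\qquad\psi_n(t)=\e\big[(-1)^{M_n}e^{itM_n/n^\beta}\big].
$$

\begin{lemma}\label{lem:parity}
For every fixed $t$ we have $\psi_n(t)\to0$ as $n\to\infty$.
\end{lemma}
\begin{proof}
Let $v$ be a unit vector with rationally independent coordinates. Put
$$
\tau^v(b)=\min\{j:S_j\cdot v\ge b\},\qquad u_v(b)=\e(-1)^{\tau^v(b)}.
$$
We claim that $u_v(b)\to0$ as $b\to\infty$. Let $b_i\to\infty$ be such that $f(x)=\lim_iu_v(b_i-x\cdot v)$ exists for all $x\in\Z^3$. The average of $f$ over the neighbours of $x$ equals $-f(x)$. After changing the sign of $f$ at the odd vertices we get a bounded harmonic function, which is constant. Thus $f(x)=-f(0)$ for odd $x$.

On the other hand, $|u_v(b+\delta)-u_v(b)|\le2\pr(S_{\tau^v(b)}\cdot v<b+\delta)$. By the renewal theorem, the overshoot of the non-arithmetic walk $S_j\cdot v$ has a limit law without atoms. There are odd $x$ with $|x\cdot v|$ arbitrarily small. Hence $f(0)=0$, which proves the claim.

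Fix an integer $d\ge2$. Suppose that $x_n/n\to v$ and $n-|x_n|\to b\in[d-1,d]$. At most one lattice point satisfies $y\cdot v=b$. So every local limit of the sets $B_n-x_n$ is $\{y\cdot v<b\}$ or $\{y\cdot v\le b\}$, and
$$
\limsup_{n\to\infty}\big|\e_{x_n}(-1)^{\tau_n}\big|\le\sup_{b\ge d-1}|u_v(b)|.
$$
The point $S_{\tau_{n-d}}/n$ is asymptotically uniform on the sphere, and $M_n\equiv\tau_n\pmod2$. Consequently,
\begin{equation}\label{eq:par}
\lim_{d\to\infty}\limsup_{n\to\infty}
\e\Big|\e\big[(-1)^{M_n}\,\big|\,S[0,\tau_{n-d}]\big]\Big|=0.
\end{equation}

Comparison with a tangent half-space shows that $\tau_n-\tau_{n-d}$ is tight for each $d$. So, for large $d'$, the path $S[\tau_{n-d},\tau_n]$ avoids $B_{n-d'}$ with probability close to one. On this event it erases only steps made after $\tau_{n-d'}$, and hence $|M_n-M_{n-d}|\le\tau_n-\tau_{n-d'}$. Therefore $M_n-M_{n-d}$ is tight. We may thus replace $e^{itM_n/n^\beta}$ by $e^{itM_{n-d}/n^\beta}$ in $\psi_n(t)$, and the lemma follows from \eqref{eq:par}.
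\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:llt}]
Apply Proposition~\ref{prop:char} in case (I) with $R=\lfloor n/4\rfloor$. Since $(-1)^{M_n}$ is a function of the endpoint of $\gamma_n$,
\begin{equation}\label{eq:dom}
|\varphi_n(t)|+|\psi_n(t)|\le C\exp\big\{-c|t|^{1/(4\beta)}\big\},\qquad|t|\le\pi n^\beta/2.
\end{equation}
By \eqref{eq:integral}, $\varphi_n(t)\to\varphi(t):=\e e^{itW}$. So $\varphi$ satisfies the same bound, and $W$ has the density
$$
p(x)=\frac1{2\pi}\int_{\mathbb R} e^{-itx}\varphi(t)\,dt,
$$
which belongs to $C^\infty(\mathbb R)$. By the inversion formula,
$$
n^\beta\pr(M_n=k)=\frac1{2\pi}\int_{|t|\le\pi n^\beta/2}
e^{-itk/n^\beta}\big(\varphi_n(t)+(-1)^k\psi_n(t)\big)\,dt.
$$
Lemma~\ref{lem:parity}, \eqref{eq:dom} and dominated convergence show that this differs from $p(k/n^\beta)$ by $o(1)$, uniformly in $k$.

Finally, let $x>0$. By Lemma~\ref{lem:small}, for each large $n$ there is a parity for which the paths of length at most $xn^\beta$ have probability at least $c$. Take $k\in[xn^\beta,xn^\beta+2]$ of this parity. Proposition~\ref{prop:lower} gives $n^\beta\pr(M_n=k)\ge c$, with $c$ depending only on $x$. Letting $n\to\infty$, we get $p(x)>0$.
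\end{proof}

\section{Proof of the power law for cycles}

In this section $\mu$ is the measure of case (II). Let $\mathcal P$ be the path from $0$ to $e_1$ in the uniform spanning tree, so that $\Lambda=|\mathcal P|+1$. The tree is the limit of the wired spanning trees of $B_n$, and it can be sampled by Wilson's algorithm rooted at infinity, see \cite{Pem,Wil96,BLPS}.

Consider a self-avoiding path $\eta$ from $0$ to $e_1$, and a self-avoiding path $\zeta$ which joins a vertex of $\eta$ to the boundary of $B_n$ and does not meet $\eta$ again. By Wilson's algorithm, the wired tree of $B_n$ contains both with probability $w(\eta)w(\zeta)F_{\eta\cup\zeta}(B_n)$. Summing over $\zeta$ and letting $n\to\infty$, we obtain
\begin{equation}\label{eq:tree}
\pr(\mathcal P=\eta)=\mu(\eta)\cp(\eta).
\end{equation}

\begin{lemma}\label{lem:second}
For all $R\ge1$ we have $\sum_{\eta\subset Q(0,R)}|\eta|^2\mu(\eta)\le CR^{3\beta-3}$.
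\end{lemma}
\begin{proof}
Close $\eta$ by the step from $e_1$ to $0$. Suppose that it visits distinct points $z_0=0,z_1,z_2$ in this order, and read indices modulo $3$. Put $\rho_i=\lfloor\frac1{10}\min_{j\ne i}\|z_i-z_j\|\rfloor$. Let $\eta_i$ be the part of $\eta$ from $z_i$ until it reaches distance $\rho_i$ from $z_i$, and let $A$ be the complement of $\eta_0\cup\eta_1\cup\eta_2$.

We sum over the three connecting paths, using $F_{V\cup V'}(A)\le F_V(A)F_{V'}(A)$. This shows that given $\eta_0,\eta_1,\eta_2$ occur with measure at most
$$
6\prod_iw(\eta_i)F_{\eta_i}H_A(\eta_i^+,z_{i+1})
\le C\prod_i\frac{g(\eta_i)}{\|z_i-z_{i+1}\|}.
$$
For the inequality we split each connecting walk at its first exit from $Q(z_i,2\rho_i)$ and at its last entry into $Q(z_{i+1},2\rho_{i+1})$.

Suppose that the shortest and the longest sides of the triangle $z_0z_1z_2$ have dyadic orders $u$ and $v$. By \eqref{eq:gsum}, the paths through $z_1$ and $z_2$ then have measure at most $Cu^{2\beta-5}v^{\beta-4}$. There are at most $Cu^3v^3$ such pairs $(z_1,z_2)$. It remains to sum $u^{2\beta-2}v^{\beta-1}$ over dyadic $u\le v\le2R$.
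\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cycle}]
We estimate $\pr(|\mathcal P|=k)$ for odd $k$, starting with the upper bound. Set
$$
f_R(k)=\mu\big(|\eta|=k,\ \sigma_R<\infty,\ \sigma_{2R}=\infty\big).
$$
By \eqref{eq:tree}, $\pr(|\mathcal P|=k)\le C\sum_RRf_R(k)$, where $R$ runs over the powers of two. The event $\{\sigma_{2R}=\infty\}$ depends only on the path after $\sigma_R$. So the transform $\widehat f_R(\theta)=\sum_je^{i\theta j}f_R(j)$ satisfies the bound of Proposition~\ref{prop:char}, and
\begin{equation}\label{eq:large}
f_R(k)=\frac1\pi\int_{-\pi/2}^{\pi/2}e^{-i\theta k}\widehat f_R(\theta)\,d\theta
\le CZ_RR^{-\beta}=CR^{-3}.
\end{equation}

Suppose now that $u:=k/R^\beta>1$. Fix $\delta>0$ with $\beta(2-\delta)>2$, and put $b=u^\delta R^{-\beta}$. We claim that
\begin{equation}\label{eq:smallR}
f_R(k)\le CZ_Rbu^{-2}=CR^{-3}u^{\delta-2}.
\end{equation}
By Lemma~\ref{lem:second}, $\sum_{j\ge k/2}f_R(j)\le CZ_Ru^{-2}$. This already gives \eqref{eq:smallR} if $b>\pi/4$.

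Otherwise let $\chi$ be a smooth function which equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Split the integral in \eqref{eq:large} by means of $\chi(\theta/b)$. The part containing $\chi(\theta/b)$ is at most
$$
C\sum_j\frac{bf_R(j)}{(1+b|j-k|)^2}\le Cb\big(Z_Ru^{-2}+Z_R(bk)^{-2}\big)\le CZ_Rbu^{-2}.
$$
The other part is at most
$$
CZ_RR^{-\beta}\int_{u^\delta}^\infty\exp\big\{-ct^{1/(4\beta)}\big\}\,dt\le CZ_Rbu^{-2}.
$$
This proves \eqref{eq:smallR}. Combining it with \eqref{eq:large}, we get
$$
\pr(|\mathcal P|=k)\le C\sum_{R^\beta\ge k}R^{-2}
+C\sum_{R^\beta<k}R^{-2}\big(R^\beta/k\big)^{2-\delta}\le Ck^{-2/\beta}.
$$

We turn to the lower bound. Start Wilson's algorithm with the branch $\gamma$ from $0$. If the walk from $e_1$ never hits $\gamma[0,\sigma_R]$, then $\mathcal P$ contains $\gamma[0,\sigma_R]$. By symmetry and \eqref{eq:Es2}, $\mathcal P$ therefore reaches norm $R$ with probability at least $cR^{\beta-2}$. On the other hand, \eqref{eq:tree} and Lemmas~\ref{lem:many} and~\ref{lem:second} give the following bounds for $\mathcal P$:
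\begin{align*}
\pr(\sigma_{KR}<\infty)&\le C\sum_{i\ge0}(2^iKR)^{\beta-2}\le C(KR)^{\beta-2},\\
\pr(\sigma_{KR}=\infty,\ |\mathcal P|>xR^\beta)&\le CK^{3\beta-2}x^{-2}R^{\beta-2},\\
\pr(\sigma_R<\infty,\ \cp\mathcal P<2\varepsilon R)&\le C\varepsilon R^{\beta-2}.
\end{align*}
Choose a large integer $K$, then a large $x$ and a small $\varepsilon$. The set
$$
\mathcal E=\big\{\eta:\sigma_R<\infty,\ \sigma_{KR}=\infty,\ |\eta|\le xR^\beta,\ \cp\eta\ge2\varepsilon R\big\}
$$
then satisfies $\pr(\mathcal P\in\mathcal E)\ge cR^{\beta-2}$. Its paths have capacity at most $CKR$. So, by \eqref{eq:tree}, $\mu(\mathcal E)\ge\varepsilon Z_R$ if $\varepsilon$ is small enough.

Given a large odd $k$, let $R$ be the largest integer with $xR^\beta\le k$, and apply Proposition~\ref{prop:lower} with $y=2x$. Capacity is subadditive, so all paths in $\mathcal E'$ have capacity at least $\varepsilon R$. Hence
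$$
\pr(|\mathcal P|=k)\ge\varepsilon R\cdot cZ_RR^{-\beta}\ge cR^{-2}\ge ck^{-2/\beta}.
$$
For each of the remaining odd $k$ the probability is positive by \eqref{eq:tree}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:erased}]
We have $\Lambda_{j+1}=k$ exactly when $S_{j+1}$ is the vertex of $\LE(S[0,j])$ lying $k-1$ steps before its end. By \cite[Lemma~7.2.1]{Law91}, the law of $\LE(S[0,j])$ is unchanged if this path is reversed and translated to start at $0$. Therefore
$$
\lim_{j\to\infty}\pr(\Lambda_j=k)=\pr\big(\gamma(k-1)=e_1\big)
=\sum_{|\eta|=k-1}\mu(\eta)\esc_\eta(e_1),
$$
where we used symmetry and \eqref{eq:laws}. As in \cite{DD}, we now average over the $k$ choices of the root of the cycle obtained by closing $\eta$. The weight $w(\eta)F_\eta$ is invariant under re-rooting and under lattice symmetries. So $\esc_\eta(e_1)$ may be replaced by $\cp(\eta)/k$. By \eqref{eq:tree}, the sum equals $\pr(\Lambda=k)/k$, and it remains to apply Theorem~\ref{thm:cycle}.
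\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} H. Agrawal and D. Dhar, Distribution of sizes of erased loops of loop-erased random walks in two and three dimensions, \emph{Phys. Rev. E} 63 (2001), 056115.

\bibitem{BM} M. T. Barlow and R. Masson, Exponential tail bounds for loop-erased random walk in two dimensions, \emph{Ann. Probab.} 38 (2010), 2379--2417.

\bibitem{BLPS} I. Benjamini, R. Lyons, Y. Peres and O. Schramm, Uniform spanning forests, \emph{Ann. Probab.} 29 (2001), 1--65.

\bibitem{BFR} B. Bollob\'as, J. A. Fill and O. Riordan, A local limit theorem for Quicksort key comparisons via multi-round smoothing, preprint, 2017.

\bibitem{Cai} G. Cai, A quadratic ancestor inequality for spanning trees, arXiv:2610.22180.

\bibitem{CLS} G. Cai, X. Li and D. Shiraishi, Characterization and scaling limit of three-dimensional loop-erased random walk and random-walk loop-catchers, arXiv:2610.12047.

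\bibitem{DD} D. Dhar and A. Dhar, Distribution of sizes of erased loops for loop-erased random walks, \emph{Phys. Rev. E} 55 (1997), R2093.

\bibitem{DT} R. L. Dobrushin and B. Tirozzi, The central limit theorem and the problem of equivalence of ensembles, \emph{Comm. Math. Phys.} 54 (1977), 173--192.

\bibitem{HLS} S. Hern\'andez-Torres, X. Li and D. Shiraishi, Sharp one-point estimates and Minkowski content for the scaling limit of three-dimensional loop-erased random walk, arXiv:2403.07256.

\bibitem{Kes} H. Kesten, On the number of self-avoiding walks, \emph{J. Math. Phys.} 4 (1963), 960--969.

\bibitem{Koz} G. Kozma, The scaling limit of loop-erased random walk in three dimensions, \emph{Acta Math.} 199 (2007), 29--152.

\bibitem{Law80} G. F. Lawler, A self-avoiding random walk, \emph{Duke Math. J.} 47 (1980), 655--693.

\bibitem{Law91} G. F. Lawler, \emph{Intersections of Random Walks}, Birkh\"auser, 1991.

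\bibitem{Law99} G. F. Lawler, Loop-erased random walk, in \emph{Perplexing Problems in Probability}, Birkh\"auser, 1999, 197--217.

\bibitem{LL} G. F. Lawler and V. Limic, \emph{Random Walk: A Modern Introduction}, Cambridge University Press, 2010.

\bibitem{LLS} X. Li, R. Liu and D. Shiraishi, Tail exponents of the three-dimensional uniform spanning tree and Abelian sandpile, arXiv:2605.19419.

\bibitem{LS19} X. Li and D. Shiraishi, One-point function estimates for loop-erased random walk in three dimensions, \emph{Electron. J. Probab.} 24 (2019); arXiv:1807.00541.

\bibitem{LS18} X. Li and D. Shiraishi, Convergence of three-dimensional loop-erased random walk in the natural parametrization, arXiv:1811.11685.

\bibitem{MDM} S. S. Manna, D. Dhar and S. N. Majumdar, Spanning trees in two dimensions, \emph{Phys. Rev. A} 46 (1992), R4471.

\bibitem{Mas} R. Masson, The growth exponent for planar loop-erased random walk, \emph{Electron. J. Probab.} 14 (2009), 1012--1073.

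\bibitem{Pem} R. Pemantle, Choosing a spanning tree for the integer lattice uniformly, \emph{Ann. Probab.} 19 (1991), 1559--1574.

\bibitem{PP} M. D. Penrose and Y. Peres, Local central limit theorems in stochastic geometry, \emph{Electron. J. Probab.} 16 (2011), 2509--2544.

\bibitem{Shi} D. Shiraishi, Growth exponent for loop-erased random walk in three dimensions, \emph{Ann. Probab.} 46 (2018), 687--774; arXiv:1310.1682.

\bibitem{Wil96} D. B. Wilson, Generating random spanning trees more quickly than the cover time, in \emph{Proc. 28th ACM Symposium on Theory of Computing}, 1996, 296--303.

\bibitem{Wil10} D. B. Wilson, The dimension of loop-erased random walk in 3D, arXiv:1008.1147.

\end{thebibliography}
\end{document}
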